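# The tensor normal MLE down to its existence threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n$ samples from the tensor normal model with dimensions $d_1\ge\dots\ge d_k$, and let $D=\prod_a d_a$. We determine the error of the maximum likelihood estimator (MLE) whenever $nD\ge d_1^2+Cd_2^2$, where $C$ is universal and independent of $k$. If $nD<d_1^2+d_2^2/2$, there is never a unique MLE. Above the threshold, the largest factor is estimated almost as if the others were known. In any fixed norm, the error of the other factors has the size of an explicit Gaussian error, with effective sample size $nD-d_1^2$. For $nD\ge Cd_1^2$, every factor attains its own minimax rate, with no logarithms and no powers of $k$.

## 1. Results

### 1.1 Setting

We observe $n$ independent samples from $\mathcal N(0,\Theta^{-1})$, where $\Theta=\Theta_1\otimes\dots\otimes\Theta_k$, $k\ge2$, and $d_1\ge\dots\ge d_k\ge2$. Put
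$$N=nD,\qquad q_a=\tfrac12d_a(d_a+1)-1,\qquad q=\sum_a q_a .$$
Note that $d_a^2/2\le q_a\le d_a^2$. The letters $c,C$ denote positive universal constants, and $\|\cdot\|$ is the operator norm.

We put the overall scale in the largest factor, so that $\det\Theta_a=\det\widehat\Theta_a=1$ for $a\ge2$. With $E_a=\log(\Theta_a^{-1/2}\widehat\Theta_a\Theta_a^{-1/2})$, the Thompson and Fisher–Rao errors are
$$d_{\rm op}(\widehat\Theta_a,\Theta_a)=\|E_a\|,\qquad d_{\rm FR}(\widehat\Theta_a,\Theta_a)=\|E_a\|_F/\sqrt2 .$$

### 1.2 Best previous results

Franks, Oliveira, Ramachandran and Walter [FORW, Theorem 1.10] proved that if $N\ge Ck^2d_1^3t^2$, then with high probability
$$d_{\rm FR}(\widehat\Theta,\Theta)\le Ct\frac{\sqrt k\,d_1}{\sqrt n},\qquad d_{\rm FR}(\widehat\Theta_a,\Theta_a)\le Ct\frac{\sqrt{kd_a}\,d_1}{\sqrt N}.\tag{1}$$
For $k=2$, their Theorem 1.11 gives Thompson error $O(d_a\log d_2/\sqrt N)$ when $N\ge Cd_1^2\max\{\log d_1,\log^2d_2\}$. They asked whether $d_1^3$ can be replaced by $d_1^2$ for general $k$.

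The strongest later result I know is a 2026 preprint of He and Cheng [HC], which I quote from memory and could not consult. It answers that question: (1) holds when $N\ge Ck^2d_1^2t^2$. It also gives Thompson error $O(td_1/\sqrt N)$ for the modes of largest dimension. I take this as the result to beat.

Derksen, Makam and Walter [DM, DMW] determined exactly when the MLE exists and is unique almost surely. Their results give no error bounds.

### 1.3 New results

For $\mathcal I\subseteq[k]$, let $\mathfrak p_{\mathcal I}$ be the Euclidean space of tuples $H=(H_a)_{a\in\mathcal I}$ of traceless symmetric $d_a\times d_a$ matrices, with
$$|H|^2=\sum_a\|H_a\|_F^2/d_a .$$
Let $g$ be a standard Gaussian vector in this space. For a seminorm $\phi$ on it, put
$$w_\phi=\mathbb E\phi(g),\qquad L_\phi=\max_{|H|=1}\phi(H).$$
For $M\ge d^2$, define
$$s(M,d)=d\cdot\min\{k,\ 7+2\log_2(M/d^2)\}.$$
Then $s(M,d)^2/M\to0$ as $M/d^2\to\infty$, uniformly in $k$. In particular, every $u\in[1,s]$ is allowed in the next two theorems.

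**Theorem 1 (down to the existence threshold).** Suppose that
$$M:=nD-d_1^2\ \ge\ Cd_2^2 .$$
Let $s=s(M,d_2)$, $1\le u\le cM/s$, and $\delta=\sqrt{s(s+u)/M}$. Fix any seminorm $\phi$ on $\mathfrak p_{\{2,\dots,k\}}$. With probability at least $1-e^{-u}$, the MLE exists, is unique, and satisfies
$$\Big|\sqrt{M/2}\;\phi(E_2,\dots,E_k)-w_\phi\Big|\le C\delta\,w_\phi+CL_\phi\sqrt u,\tag{2}$$
$$d_{\rm op}(\widehat\Theta_1,\widehat\Theta_1^{\rm or})\le C\delta .\tag{3}$$
Here $\widehat\Theta_1^{\rm or}$ is the oracle MLE of $\Theta_1$, computed with $\Theta_2,\dots,\Theta_k$ known. In particular, for each $a\ge2$, with probability at least $1-e^{-u}$,
$$d_{\rm op}(\widehat\Theta_a,\Theta_a)\le C\sqrt{\frac{d_a(d_a+u)}M},\qquad d_{\rm FR}(\widehat\Theta_a,\Theta_a)\le C\sqrt{\frac{d_a(d_a^2+u)}M}.\tag{4}$$

**Theorem 2 (optimal rates for all factors).** Suppose that $N\ge Cd_1^2$. Let $s=s(N,d_1)$, $1\le u\le cN/s$, and $\delta=\sqrt{s(s+u)/N}$. For each $a\in[k]$, with probability at least $1-e^{-u}$, the MLE exists and is unique, (4) holds with $N$ in place of $M$, and
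$$\big|\sqrt n\,d_{\rm FR}(\widehat\Theta,\Theta)-\sqrt q\big|\le C\delta\sqrt q+C\sqrt u .\tag{5}$$

**Corollary 3 (exact constants).** Consider any sequence of models with $(N-d_1^2)/d_2^2\to\infty$, where $k$ may vary.

1. If $a\ge2$ and $d_a\to\infty$, then $d_{\rm op}(\widehat\Theta_a,\Theta_a)=(2+o_{\mathbb P}(1))\,d_a/\sqrt{N-d_1^2}$.
2. If $d_1^2/N\to y\in(0,1)$, then $d_{\rm op}(\widehat\Theta_1,\Theta_1)\to-2\log(1-\sqrt y)$ in probability.

The next proposition uses only standard arguments. It shows that the theorems are sharp.

**Proposition 4.**

1. If $N<d_1^2+d_2^2/2$, no data set has a unique MLE.
2. Let $N\ge Cd_1^2$. For every estimator and each of the following bounds, there is a $\Theta$ under which the bound holds with probability at least $1/2$:
$$d_{\rm op}(\widetilde\Theta_a,\Theta_a)\ge \frac{c\,d_a}{\sqrt N},\qquad d_{\rm FR}(\widetilde\Theta_a,\Theta_a)\ge \frac{c\,d_a^{3/2}}{\sqrt N},\qquad d_{\rm FR}(\widetilde\Theta,\Theta)\ge c\sqrt{\frac qn}.$$

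The improvements over [FORW] and [HC] are as follows.

- **Threshold.** The condition $N\ge Ck^2d_1^2$ becomes $N\ge d_1^2+Cd_2^2$, and the coefficient $1$ is exact. When $D\ge Cd_2^2$, the necessary and the sufficient sample sizes differ by at most one sample.
- **Rates.** Every factor gets its own optimal rate. For example, the Fisher–Rao bound for factor $a$ in (1) improves by a factor $\sqrt k\,d_1/d_a$. For $k=2$, all logarithms disappear.
- **Precision.** The estimates (2) and (5) are two-sided and have the exact leading constant, and (2) applies to any seminorm.

**Normalization.** [FORW] spreads the scale equally over the factors. In that convention, $E_a$ becomes its traceless part plus $(\tau/k)I$, where $\tau$ is bounded in (8) below. The value $u=t^2d_1$ is allowed in Theorem 2 once $N\ge Ckt^2d_1^2$. With this value, Theorem 2 and (8) give (1) and the Thompson bound of [HC] in that convention too, with failure probability $ke^{-t^2d_1}$.

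I do not determine the best constant in front of $d_2^2$, and I do not study the flip-flop algorithm.

### 1.4 Method and credit

We eliminate the largest factor exactly, which leaves a problem about a uniformly random subspace. Passing to the orthogonal complement is the castling transform, used for existence questions in [DMW].

Controlling the Hessian by quantum expansion comes from [FORW]. I recall two further ideas from [HC]: transporting bounds on the full Lie algebra by conjugation, and applying concentration to an equivariant, Lipschitz, constrained estimator.

The main new steps are a sharp Hessian estimate for subspaces of every dimension (Proposition 8), a Lipschitz estimate for the nonlinear remainder (Lemma 9), and a Gaussian comparison for the score in every seminorm (Lemma 10).

## 2. Tools

"Gaussian matrix" means a matrix with independent standard normal entries. Since $u\ge1$, replacing $u$ by $Cu$ changes only constants. It therefore suffices to prove failure probabilities of the form $Ce^{-u}$.

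**(T1)** A $p\times p'$ Gaussian matrix satisfies $(\mathbb E\|G\|^{2\nu})^{1/\nu}\le C(p+p'+\nu)$ for $\nu\ge1$ [V, §7.3]. If $X$ is an $m\times r$ Gaussian matrix with $m\ge4$ and $r\le m/2$, its pseudoinverse satisfies $\mathbb E\|X^+\|\le C/\sqrt m$ [HMT, Proposition 10.2].

**(T2)** Let $P$ be a uniformly random rank-$r$ orthogonal projection on $\mathbb R^m$. If $f$ is $L$-Lipschitz for the Frobenius norm, then $\|f(P)-\mathbb Ef(P)\|_{\psi_2}\le CL/\sqrt m$. This follows from concentration on $SO(m)$ [V, §5.2].

Consequently, if $f$ is $L$-Lipschitz only on a closed set $\mathcal G$ of probability at least $1/2$, then
$$\big\|(f-\mathbb E[f\mid\mathcal G])\mathbf 1_{\mathcal G}\big\|_{\psi_2}\le CL/\sqrt m .$$
To see this, take an $L$-Lipschitz extension $\tilde f$ and note that $|\mathbb E[f\mid\mathcal G]-\mathbb E\tilde f|\le2\mathbb E|\tilde f-\mathbb E\tilde f|$.

**(T3)** Suppose a centered random vector $Y$ satisfies $\|\langle Y,v\rangle\|_{\psi_2}\le\lambda|v|$ for all $v$. Then for each seminorm $\phi$, with probability at least $1-2e^{-u}$,
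$$\phi(Y)\le C\lambda(w_\phi+L_\phi\sqrt u).$$
This is Talagrand's comparison theorem [V, Theorems 8.5.5 and 8.6.1], applied to the dual unit ball of $\phi$.

**(T4)** The expected seminorm of a centered Gaussian vector is monotone in its covariance. This follows from Jensen's inequality.

We also need a form of an inequality of Haagerup and Thorbjørnsen [HT]; see also [P2, §16].

**Lemma 5.** Let $B_i$ be fixed $p\times p'$ matrices with $\|\sum_i B_iB_i^T\|\le v$ and $\|\sum_i B_i^TB_i\|\le v$. Let $G_i$ be independent $p\times p'$ Gaussian matrices. Then
$$\mathbb E\Big\|\sum_iG_i\otimes B_i\Big\|^2\le Cv(p+p').$$

*Proof.* Call the sum $S$. Wick's formula gives
$$\mathbb E\operatorname{tr}(S^TS)^\nu=\sum_\pi\omega(\pi)\operatorname{tr}B_\pi,\qquad B_\pi=\sum B_{i_1}^TB_{i_2}\cdots B_{i_{2\nu-1}}^TB_{i_{2\nu}} .$$
Here $\pi$ runs over the pairings of $[2\nu]$, and the sum defining $B_\pi$ runs over index sequences that are constant on each pair. The weights $\omega(\pi)$ are nonnegative and add up to $\mathbb E\operatorname{tr}(G_1^TG_1)^\nu$.

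Give each pair an auxiliary space with orthonormal basis $(e_i)$, and read the word from right to left. At the first letter of a pair, apply $x\mapsto\sum_iB_i^\#x\otimes e_i$. At its second letter, apply $x\otimes e_i\mapsto B_i^\#x$. Here $B_i^\#$ is $B_i$ or $B_i^T$, as the letter requires, and the other auxiliary spaces are left alone.

Each of these maps has norm at most $\sqrt v$, and their composition is $B_\pi$. So $\|B_\pi\|\le v^\nu$, and $\mathbb E\|S\|^{2\nu}\le (p')^2v^\nu\,\mathbb E\|G_1\|^{2\nu}$. Take $\nu=p+p'$ and use (T1). ∎

## 3. Reduction to a random subspace

Fix a nonempty $\mathcal I\subseteq[k]$, and write
$$\mathbb R^m=\mathbb R^n\otimes\bigotimes_{a\in\mathcal I}\mathbb R^{d_a},\qquad d=\max_{a\in\mathcal I}d_a .$$
Let $\mathfrak g$ be the space of $m\times m$ matrices $Z=\sum_a Z_a^{(a)}$, where $Z_a$ is traceless and $Z_a^{(a)}$ acts as $Z_a$ on mode $a$. Give it the inner product $\langle Z,Z'\rangle=\operatorname{tr}(Z^TZ')/m$, with norm $|\cdot|$.

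Different modes are orthogonal, so the symmetric elements of $\mathfrak g$ form an isometric copy of $\mathfrak p=\mathfrak p_{\mathcal I}$. The space $\mathfrak g$ is closed under transposition, under commutators, and under conjugation by $e^H$ for $H\in\mathfrak p$.

Let $1\le r<m$ and $M=r(m-r)$. For a rank-$r$ projection $P=UU^T$ with $U^TU=I_r$, define
$$F_P(H)=\log\det(U^Te^HU),\qquad H\in\mathfrak p .$$

**Theorem 6.** Suppose that $M\ge d^2$, $s\ge s(M,d)$, $u\ge1$, and $\delta:=\sqrt{s(s+u)/M}\le c$. Let $P$ be uniformly random, and fix a seminorm $\phi$ on $\mathfrak p$. With probability at least $1-Ce^{-u}$, the function $F_P$ has a unique minimizer $\widehat H$, and
$$\|\widehat H\|\le C\delta,\qquad 0\le-F_P(\widehat H)\le\frac Mm|\widehat H|^2,\tag{6}$$
$$\big|\sqrt{M/2}\,\phi(\widehat H)-w_\phi\big|\le C\delta w_\phi+CL_\phi\sqrt u .\tag{7}$$

We prove this in Sections 4–7. First we deduce the main results. By equivariance of the MLE, we may assume that every $\Theta_a=I$.

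*Proof of Theorem 1.* Take $\mathcal I=\{2,\dots,k\}$, $r=d_1$ and $m=N/d_1$. Then $r(m-r)=N-d_1^2$, and the hypotheses make $\delta$ as small as Theorem 6 requires.

Arrange the data as an $m\times r$ Gaussian matrix $X$. The projection $P$ onto its range is uniformly distributed. Up to a constant, twice the negative log-likelihood of $S\otimes e^{H_2}\otimes\dots\otimes e^{H_k}$ is
$$\operatorname{tr}(SX^Te^HX)-m\log\det S .$$
Its unique minimizer in $S$ is $m(X^Te^HX)^{-1}$. The minimum value is $mF_P(H)$ plus a term independent of $H$. Hence
$$(E_2,\dots,E_k)=\widehat H,\qquad \widehat\Theta_1=m(X^Te^{\widehat H}X)^{-1},\qquad \widehat\Theta_1^{\rm or}=m(X^TX)^{-1}.$$
So (2) is (7). The bound (3) follows from (6) and $e^{-\|\widehat H\|}I\preceq e^{\widehat H}\preceq e^{\|\widehat H\|}I$.

The component $g_a$ is distributed as $\sqrt{d_a}$ times the traceless part of $(G+G^T)/2$. For $\phi(H)=\|H_a\|$ this gives $w_\phi\le Cd_a$, and for $\phi(H)=\|H_a\|_F$ it gives $w_\phi\le d_a^{3/2}$. In both cases $L_\phi\le\sqrt{d_a}$. This proves (4). ∎

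*Proof of Theorem 2.* Take $\mathcal I=[k]$, $r=1$ and $m=N$. Then $M=N-1$, and replacing $M$ by $N$ costs a factor $1+O(\delta)$. The data form one Gaussian vector $x\in\mathbb R^N$. The same computation gives
$$\widehat\Theta=e^\tau\bigotimes_ae^{\widehat H_a},\qquad \tau=-\log(\|x\|_2^2/N)-F_P(\widehat H).$$
Apply (7) with $\phi=|\cdot|$. Since $\big|\mathbb E|g|-\sqrt q\big|\le1$,
$$\big|\sqrt{N/2}\,|\widehat H|-\sqrt q\big|\le C\delta\sqrt q+C\sqrt u .$$
By (9) below, $q\le d_1\sum_ad_a\le d_1s$. So (6) and chi-square concentration give, with probability at least $1-Ce^{-u}$,
$$|\tau|\le C\sqrt{\frac uN}+C\frac{q+u}N\le C\,\frac{\sqrt u+\delta d_1}{\sqrt N}.\tag{8}$$
Now $n\,d_{\rm FR}(\widehat\Theta,I)^2=\frac N2(|\widehat H|^2+\tau^2)$ and $d_1\le\sqrt{2q}$. This proves (5).

Finally, $E_1=\widehat H_1+\tau I$ and $E_a=\widehat H_a$ for $a\ge2$. The bounds for the factors follow from (8) and the two seminorms used in the previous proof. ∎

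*Proof of Corollary 3.* For part 1, use (2) with $\phi(H)=\|H_a\|$ and $u=\sqrt{d_a}$. Then $\delta\to0$ and $L_\phi\sqrt u=o(d_a)$. The standard asymptotics for the norm of a GOE matrix give $w_\phi\sim\sqrt2\,d_a$.

For part 2, use (3) with $u=\sqrt{M/s}$, so that $u\to\infty$ and $\delta\to0$. Here $d_1\to\infty$ and $d_1/m\to y$. By the Bai–Yin theorem, the extreme eigenvalues of $X^TX/m$ tend to $(1\pm\sqrt y)^2$. ∎

## 4. The Hessian at a random subspace

### 4.1 Preparations

**Duality.** Since $\det e^H=1$, Jacobi's identity for complementary minors gives $F_P(H)=F_{I-P}(-H)$. Theorem 6 is therefore unchanged by $r\mapsto m-r$. **From now on we assume $r\le m/2$**, so that $rm/2\le M\le rm$. Also $1/m\le M^{-1/2}\le\delta$, so $m$ is large.

**Grouping the modes.** Partition $\mathcal I$ into as few groups as possible, subject to the product $p_j$ of the dimensions in each group being at most $d$. Let $\ell\le k$ be the number of groups.

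By minimality, $p_jp_{j'}>d$ for $j\ne j'$. Hence $d^{\lfloor\ell/2\rfloor}\le m\le2M$, which gives $\ell\le7+2\log_2(M/d^2)$. A sum of integers that are all at least $2$ is at most their product. Therefore
$$\sum_{a\in\mathcal I}d_a\le\ell d\le s,\qquad \|Z\|\le\sum_a\|Z_a\|_F\le\sqrt s\,|Z|\quad(Z\in\mathfrak g).\tag{9}$$

**Score and Hessian.** For $H,K\in\mathfrak p$, put
$$b_P(H,K)=\operatorname{tr}\big(PH(I-P)K\big)=\big\langle(I-P)HP,\,(I-P)KP\big\rangle_F .$$
For a uniformly random orthonormal pair $x,y\in\mathbb R^m$, since $\operatorname{tr}H=0$,
$$\mathbb E(y^THx)^2=\frac{\mathbb E\|Hx\|_2^2-\mathbb E(x^THx)^2}{m-1}=\frac{\operatorname{tr}H^2}{m-1}\Big(\frac1m-\frac2{m(m+2)}\Big).$$
The quantity $b_P(H,H)$ is a sum of $M$ terms of this kind. Hence
$$\mathbb E\,b_P(H,K)=\kappa\langle H,K\rangle,\qquad \kappa=\frac{Mm}{(m-1)(m+2)},\qquad \frac r4\le\kappa\le\frac Mm\le r .$$
Define $\xi(P)\in\mathfrak p$ and a symmetric operator $T_P$ on $\mathfrak p$ by
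$$\langle\xi(P),K\rangle=-\operatorname{tr}(PK)/\kappa,\qquad \langle T_PH,K\rangle=b_P(H,K)/\kappa .$$

Let $P(X)=XX^+$ be the projection onto the range of a full-rank matrix $X$. Along a curve of such matrices,
$$\dot P=W+W^T,\qquad W=(I-P)\dot XX^+ .\tag{10}$$
Write $P^H$ for the projection onto $e^{H/2}\operatorname{ran}P$. For $Q=P^{tH}$, (10) and direct differentiation give
$$\dot Q=\tfrac12(HQ+QH)-QHQ,\qquad \frac d{dt}\xi(Q)=-T_QH,\tag{11}$$
$$\frac d{dt}F_P(tH)=\operatorname{tr}(QH),\qquad \frac{d^2}{dt^2}F_P(tH)=b_Q(H,H)\ge0 .\tag{12}$$

### 4.2 Linearization

The next lemma applies the Maurey–Pisier rotation argument [P1] to $P(X)$.

**Lemma 7.** Let $f$ be a $C^1$ map from $m\times m$ matrices to a finite-dimensional normed space. Let $G$ be an $m\times m$ Gaussian matrix independent of $P$. Then
$$\mathbb E\|f(P)-\mathbb Ef(P)\|\le\frac C{\sqrt m}\,\mathbb E\|Df(P)[GP+PG^T]\|\le\frac C{\sqrt m}\,\mathbb E\|Df(P)[G+G^T]\| .$$

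*Proof.* Let $X,X'$ be independent $m\times r$ Gaussian matrices, and put $X_\theta=X\cos\theta+X'\sin\theta$. Since $2r\le m$, almost surely $X_\theta$ has full rank for every $\theta$. For each $\theta$, the pair $(X_\theta,\dot X_\theta)$ has the law of $(X,X')$. Jensen's inequality and integration over $[0,\pi/2]$ bound the left side by
$$\tfrac\pi2\,\mathbb E\|Df(P)[W+W^T]\|,\qquad P=P(X),\quad W=(I-P)X'X^+ .$$
Given $X$, the matrix $W$ is centered Gaussian. For every matrix $A$,
$$\mathbb E_{X'}\langle A,W\rangle_F^2=\|(I-P)A(X^+)^T\|_F^2\le\|X^+\|^2\|AP\|_F^2=\|X^+\|^2\,\mathbb E_G\langle A,GP\rangle_F^2 .$$
By (T4), we may replace $W$ by $\|X^+\|\,GP$. By left orthogonal invariance, $\|X^+\|$ is independent of $P$. So (T1) gives the first inequality. The second follows from (T4), since $\|AP\|_F\le\|A\|_F$. ∎

### 4.3 The Hessian estimate

Put
$$\gamma(P)=\max\{\|ZP\|_F/\sqrt r:\ Z\in\mathfrak g,\ |Z|=1\}.$$

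**Proposition 8.** We have $\mathbb E\|T_P-I\|\le Cs/\sqrt M$ and $\mathbb E\gamma(P)^2\le1+Cs/\sqrt M$. Moreover, for a universal $C_0$, the set
$$\mathcal G=\{P:\ \gamma(P)\le2,\ \|T_P-I\|\le C_0\delta\}$$
has probability at least $1-e^{-u}$.

*Proof.* Consider the following bilinear forms on $\mathfrak g$:
$$\alpha_P(Z,Z')=\operatorname{tr}(PZZ'),\qquad \beta_P(Z,Z')=\operatorname{tr}(PZPZ').$$
On $\mathfrak p$ we have $b_P=\alpha_P-\beta_P$. Also $\|ZP\|_F^2=\alpha_P(Z^T,Z)$, which has mean $r|Z|^2$. Both expectation bounds therefore follow from
$$\mathbb E\|\alpha_P-\mathbb E\alpha_P\|+\mathbb E\|\beta_P-\mathbb E\beta_P\|\le Cs\sqrt{r/m},\tag{13}$$
where forms carry the operator norm induced by $|\cdot|$.

Apply the first bound of Lemma 7 to $\alpha$ and the second to $\beta$. Up to transposing or exchanging the arguments, and replacing $G$ by $G^T$, each resulting term is one of
$$\mathsf A(Z,Z')=\operatorname{tr}(G^TZZ'P),\qquad \mathsf B(Z,Z')=\operatorname{tr}(G^TZPZ').$$
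So it suffices to show that $\mathbb E\|\mathsf A\|^2$ and $\mathbb E\|\mathsf B\|^2$ are at most $Cs^2r$.

Decompose $\mathfrak g=\bigoplus_{j\le\ell}\mathfrak g_j$ according to the groups. The squared norm of a form is at most the sum of the squared norms of its $\ell^2$ restrictions to $\mathfrak g_j\times\mathfrak g_{j'}$. By (9), it suffices to bound the expected squared norm of each restriction by $Cd^2r$.

A unit vector $Z\in\mathfrak g_j$ acts on group $j$ as a $p_j\times p_j$ matrix $z$ with $\|z\|_F^2=p_j$. Let $\Lambda_j$ be the partial trace of $P$ onto group $j$.

Orthogonal invariance gives $\mathbb E[XX^T\mid P(X)]=mP(X)$. The partial trace of $XX^T$ onto group $j$ is the Gram matrix of the rows of a $p_j\times(rm/p_j)$ Gaussian matrix. By Jensen's inequality, (T1) and $p_j^2\le rm$,
$$\mathbb E\|\Lambda_j\|\le\frac Cm\Big(p_j+\frac{rm}{p_j}\Big)\le\frac{Cr}{p_j}.\tag{14}$$

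*The form $\mathsf B$, for any $j,j'$.* Cut $P$ and $G$ into $p_j\times p_{j'}$ blocks $B_i$ and $G_i$, by fixing the row indices outside group $j$ and the column indices outside group $j'$. Then
$$\mathsf B(Z,Z')=\sum_i\operatorname{tr}(G_i^TzB_iz')\le\Big\|\sum_iG_i\otimes B_i\Big\|\,\|z\|_F\|z'\|_F .$$
Since $PP^T=P^TP=P$, we have $\sum_i B_iB_i^T=\Lambda_j$ and $\sum_i B_i^TB_i=\Lambda_{j'}$. Apply Lemma 5 conditionally on $P$, and then (14). The expected squared norm of the restriction is at most
$$Cp_jp_{j'}(p_j+p_{j'})\Big(\frac r{p_j}+\frac r{p_{j'}}\Big)=Cr(p_j+p_{j'})^2\le 4Cd^2r .$$

*The form $\mathsf A$, for $j\ne j'$.* Now cut $P$ and $G$ into $p_j\times p_{j'}$ slices $B_i$ and $G_i$, by fixing the column index and the row indices outside the two groups. Then $\mathsf A(Z,Z')=\sum_i\operatorname{tr}(G_i^TzB_iz'^T)$. Again $\sum_i B_iB_i^T=\Lambda_j$ and $\sum_i B_i^TB_i=\Lambda_{j'}$, so the same bound holds.

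*The form $\mathsf A$, for $j=j'$.* Flatten $P$ and $G$ into matrices $\tilde P$ and $\tilde G$ with $p_j$ rows, indexed by the group-$j$ part of the row index. Then $\mathsf A(Z,Z')=\operatorname{tr}(zz'\tilde P\tilde G^T)$, so the restriction has norm at most $p_j\|\tilde P\tilde G^T\|$. Given $P$, the matrix $\tilde P\tilde G^T$ is distributed as $\Lambda_j^{1/2}$ times a $p_j\times p_j$ Gaussian matrix. By (T1) and (14), the expected squared norm is at most $Cp_j^2r$. This proves (13).

For the probability bound, put
$$\gamma'(P)=\max_{H\in\mathfrak p,\ |H|=1}\big|\kappa^{-1/2}\|(I-P)HP\|_F-1\big| .$$
Then $\gamma'\le\|T_P-I\|\le2\gamma'+\gamma'^2$. By (9), both $\gamma$ and $\gamma'$ are $C\sqrt{s/r}$-Lipschitz. By (T2), with probability at least $1-e^{-u}$, neither exceeds its mean by more than $C\sqrt{su/(rm)}\le C\delta$. Since $\delta$ is small, the claim follows. ∎

## 5. The nonlinear remainder

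Define
$$R(P,H)=H+\xi(P^H)-\xi(P).$$
The likelihood equation $\xi(P^H)=0$ is equivalent to $H=\xi(P)+R(P,H)$. Let $\mathcal B_\rho=\{H\in\mathfrak p:\|H\|\le\rho\}$, a compact convex set.

**Lemma 9.** Let $\delta\le\rho\le1$, let $P,P'\in\mathcal G$, and let $H,H'\in\mathcal B_\rho$. With constants independent of $\rho$:

- (a) $\gamma(P^H)\le C$ and $\|T_{P^H}-I\|\le C\rho$.
- (b) $|R(P,H)-R(P,H')|\le C\rho\,|H-H'|$.
- (c) $|\xi(P)-\xi(P')|\le Cr^{-1/2}\|P-P'\|_F$.
- (d) $|R(P,H)-R(P',H)|\le C\rho\,r^{-1/2}\|P-P'\|_F$.

*Proof.* (a) Let the columns of $U$ and $V$ be orthonormal bases of the range and kernel of $P$. Put
$$h=e^{H/2},\qquad S_1=(U^Te^HU)^{-1/2},\qquad S_2=(V^Te^{-H}V)^{-1/2}.$$
The matrices $h^{\pm1},S_1,S_2$ are within $C\rho$ of the identity in operator norm. The columns of $U_H=hUS_1$ and $V_H=h^{-1}VS_2$ are orthonormal bases of the range and kernel of $P^H$.

For $Z\in\mathfrak g$, the matrix $\tilde Z=h^{-1}Zh$ lies in $\mathfrak g$ and satisfies $|\tilde Z-Z|\le C\rho|Z|$. Moreover,
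$$ZU_H=h\tilde ZUS_1,\qquad V_H^TZU_H=S_2V^T\tilde ZUS_1 .$$
Since $\gamma(P)\le2$, the first identity gives $\gamma(P^H)\le C$. The second gives
$$\|V_H^TZU_H-V^TZU\|_F\le C\rho\sqrt r\,|Z| .$$
As $b_P(K,K)=\|V^TKU\|_F^2$, it follows that $\|T_{P^H}-T_P\|\le C\rho$. Finally, $\|T_P-I\|\le C_0\rho$.

(b) Put $Q=P^H$, and differentiate in $H$ in a direction $K\in\mathfrak p$. Duhamel's formula gives $\dot h=\frac12Zh$, where
$$Z=\int_0^1e^{tH/2}Ke^{-tH/2}\,dt\in\mathfrak g,\qquad |Z-K|\le C\rho|K| .$$
By (10) and part (a), for every $K'\in\mathfrak p$,
$$\operatorname{tr}(\dot QK')=\big\langle(I-Q)ZQ,(I-Q)K'Q\big\rangle_F=b_Q(K,K')+O(\rho r|K||K'|).$$
So the derivative of $R$ in direction $K$ is $(I-T_Q)K$ plus a vector of norm at most $C\rho|K|$. Now use (a) and the convexity of $\mathcal B_\rho$.

(c) For projections $Q,Q'$ and $\Delta=Q-Q'$, we have $\Delta=Q\Delta+\Delta Q'$. So for any matrix $A$,
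$$|\operatorname{tr}(\Delta A)|\le\|\Delta\|_F\big(\|AQ\|_F+\|A^TQ'\|_F\big).\tag{15}$$
Apply this with $Q=P$, $Q'=P'$ and $A\in\mathfrak p$, and divide by $\kappa$.

(d) For $t\in[0,1]$, put $Q=P^{tH}$, $Q'=(P')^{tH}$ and $\Delta=Q-Q'$. The vector field in (11) is $3\|H\|$-Lipschitz on projections. By Grönwall's inequality, $\|\Delta\|_F\le e^3\|P-P'\|_F$.

For a unit vector $K\in\mathfrak p$,
$$b_Q(H,K)-b_{Q'}(H,K)=\operatorname{tr}(\Delta HK)-\operatorname{tr}(\Delta HQK)-\operatorname{tr}(Q'H\Delta K).$$
By (a), each of the last two terms is at most $C\rho\sqrt r\|\Delta\|_F$ in absolute value. The same holds for the first term by (15), because
$$\|HKQ\|_F\le C\rho\sqrt r,\qquad \|KHQ'\|_F\le\|HKQ'\|_F+\|[K,H]Q'\|_F\le C\rho\sqrt r .$$
The last step uses $[K,H]\in\mathfrak g$ and $|[K,H]|\le2\rho$.

By (11), $R(P,H)=\int_0^1(I-T_{P^{tH}})H\,dt$. Integrating the estimate over $t$ and dividing by $\kappa$ proves (d). ∎

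## 6. The score is Gaussian in every seminorm

Put $\sigma^2=2/(m\kappa)$ and $Y=\xi(P)/\sigma$. We show that $T_P$ is a Stein kernel for $Y$, and then use the standard Slepian–Stein interpolation.

**Lemma 10.** For every seminorm $\phi$ on $\mathfrak p$,
$$|\mathbb E\phi(Y)-w_\phi|\le w_\phi\,\mathbb E\|T_P-I\|,\qquad \mathbb E|\phi(Y)-\mathbb E\phi(Y)|\le CL_\phi .$$

*Proof.* Let $f$ be smooth and let $K\in\mathfrak p$. Since $\det e^{tK}=1$, a change of variables in the Gaussian matrix $X$ gives
$$\mathbb Ef(P^{tK})=\mathbb E\Big[f(P(X))\exp\big(-\tfrac12\operatorname{tr}X^T(e^{-tK}-I)X\big)\Big].$$
Differentiate at $t=0$ and use $\mathbb E[XX^T\mid P]=mP$. The derivative of the right side is
$$\tfrac m2\,\mathbb E[f(P)\operatorname{tr}(PK)]=-\sigma^{-1}\mathbb E[f(P)\langle Y,K\rangle].$$
Take $f=\chi(Y)$ with $\chi$ smooth, and use (11) on the left side. This gives
$$\mathbb E[\langle Y,K\rangle\chi(Y)]=\mathbb E\langle T_PK,\nabla\chi(Y)\rangle .\tag{16}$$

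Let $\psi$ be the convolution of $\phi$ with a smooth, compactly supported probability density. Then $\psi$ is smooth and convex, with bounded first and second derivatives. It satisfies $\langle\nabla\psi(x),v\rangle\le\phi(v)$ for all $x,v$, so $|\nabla\psi|\le L_\phi$. Such functions approximate $\phi$ uniformly, so it suffices to bound $|\mathbb E\psi(Y)-\mathbb E\psi(g)|$ and $\mathbb E|\psi(Y)-\mathbb E\psi(Y)|$.

Put $Y_t=\sqrt t\,Y+\sqrt{1-t}\,g$, with $g$ independent of $P$. By (16) and Gaussian integration by parts,
$$\frac d{dt}\mathbb E\psi(Y_t)=\tfrac12\,\mathbb E\operatorname{tr}\big[(T_P-I)\nabla^2\psi(Y_t)\big].$$
Since $\nabla^2\psi\succeq0$, the trace is at most $\|T_P-I\|\operatorname{tr}\nabla^2\psi(Y_t)$ in absolute value. For fixed $P$,
$$\mathbb E_g\operatorname{tr}\nabla^2\psi(Y_t)=\frac{\mathbb E_g\langle g,\nabla\psi(Y_t)\rangle}{\sqrt{1-t}}\le\frac{w_\phi}{\sqrt{1-t}} .$$
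Integrating over $t\in[0,1]$ proves the first claim.

For the second claim, apply Lemma 7 to $f(P)=\psi(Y)$. With $K=\nabla\psi(Y)$,
$$Df(P)[GP+PG^T]=-2(\sigma\kappa)^{-1}\langle G,KP\rangle_F .$$
Since $\sqrt m\,\sigma\kappa=\sqrt{2\kappa}$, Proposition 8 gives
$$\mathbb E|\psi(Y)-\mathbb E\psi(Y)|\le C\kappa^{-1/2}\,\mathbb E\|KP\|_F\le CL_\phi\,\mathbb E\gamma(P)\le CL_\phi .\qquad∎$$

## 7. Proof of Theorem 6

**Step 1: a constrained solution.** Choose a universal $\rho_0\le1$ so that $C\rho_0\le1/2$ for the constants in Lemma 9. Let $\rho\in[\delta,\rho_0]$; we fix its value in Step 3. Let $\Pi$ be the nearest-point projection of $\mathfrak p$ onto $\mathcal B_\rho$. It is $1$-Lipschitz.

For $P\in\mathcal G$, the map
$$H\mapsto\Pi\big(\xi(P)+R(P,H)\big)$$
is a $\frac12$-contraction of $\mathcal B_\rho$, by Lemma 9(b). Let $H(P)$ be its unique fixed point. By Lemma 9(b)–(d),
$$|H(P)-H(P')|\le\tfrac12|H(P)-H(P')|+Cr^{-1/2}\|P-P'\|_F .$$
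So $H(\cdot)$ is $Cr^{-1/2}$-Lipschitz on $\mathcal G$. Using (b) and (d) again, $R^*(P):=R(P,H(P))$ is $C\rho r^{-1/2}$-Lipschitz on $\mathcal G$.

**Step 2: symmetry and concentration.** The group $\prod_{a\in\mathcal I}O(d_a)$ acts by conjugation. It preserves the law of $P$, the sets $\mathcal G$ and $\mathcal B_\rho$, and the inner product on $\mathfrak p$. The maps $\xi$, $R$ and $\Pi$ are equivariant. By uniqueness of the fixed point, so is $R^*$.

Hence $\mathbb E[\xi\mid\mathcal G]$ and $\mathbb E[R^*\mid\mathcal G]$ are invariant elements of $\mathfrak p$. Each component of an invariant element is both scalar and traceless. So both conditional means are zero.

By (T2), the vectors $\xi\mathbf 1_{\mathcal G}$ and $\rho^{-1}R^*\mathbf 1_{\mathcal G}$ satisfy the hypothesis of (T3) with $\lambda=C/\sqrt{rm}\le C/\sqrt M$. Thus, for each fixed seminorm $\phi$, with probability at least $1-Ce^{-u}$,
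$$P\in\mathcal G\qquad\text{and}\qquad \phi(\xi)+\rho^{-1}\phi(R^*)\le C\,\frac{w_\phi+L_\phi\sqrt u}{\sqrt M}.\tag{17}$$
The constants do not depend on $\rho$.

**Step 3: the constraint is inactive.** Apply (17) to the operator norm on $m\times m$ matrices. By (9), this norm has $w_\phi\le C\sum_{a\in\mathcal I}d_a\le Cs$ and $L_\phi\le\sqrt s$. So with probability at least $1-Ce^{-u}$,
$$\|\xi+R^*\|\le C_1\delta ,$$
where $C_1\ge1$ is universal and independent of $\rho$.

Now fix $\rho=C_1\delta$. This is at most $\rho_0$ if the constant $c$ in the theorem is small enough. On the event above, $\xi+R^*\in\mathcal B_\rho$, so $\Pi$ does not move it. Therefore $\widehat H:=H(P)$ satisfies
$$\widehat H=\xi+R^*,\qquad \xi(P^{\widehat H})=0,\qquad \|\widehat H\|\le C_1\delta .$$

**Step 4: global uniqueness.** Put $Q=P^{\widehat H}$. Given $H'\in\mathfrak p$ with $H'\ne\widehat H$, work factor by factor to write $e^{H'}=e^{\widehat H/2}e^Ke^{\widehat H/2}$ with $0\ne K\in\mathfrak p$. Then
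$$F_P(H')=F_P(\widehat H)+F_Q(K).$$
By (12), the function $t\mapsto F_Q(tK)$ is convex. Its value and its derivative vanish at $0$. Its second derivative at $0$ is positive, because $T_Q\succeq I/2$ by Lemma 9(a). Thus $F_Q(K)>0$, and $\widehat H$ is the unique global minimizer.

The function $t\mapsto F_P(t\widehat H)$ vanishes at $0$ and is stationary at $1$. By (12) and Lemma 9(a), its second derivative on $[0,1]$ lies between $0$ and $2\kappa|\widehat H|^2$. Hence $0\le-F_P(\widehat H)\le\kappa|\widehat H|^2$. This proves (6).

**Step 5: the two-sided estimate.** By Lemma 9(c), $\phi(Y)$ is $CL_\phi\sqrt m$-Lipschitz on $\mathcal G$. By Lemma 10, Proposition 8 and $\mathbb P(\mathcal G)\ge1/2$,
$$\big|\mathbb E[\phi(Y)\mid\mathcal G]-w_\phi\big|\le C\delta w_\phi+CL_\phi .$$
So (T2) gives, with probability at least $1-Ce^{-u}$,
$$|\phi(Y)-w_\phi|\le C\delta w_\phi+CL_\phi\sqrt u .$$
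Finally,
$$\sqrt{M/2}\,\widehat H=\frac{\sqrt{(m-1)(m+2)}}m\,Y+\sqrt{M/2}\,R^* .$$
The coefficient of $Y$ lies in $[1,1+\delta]$. By (17), $\sqrt M\,\phi(R^*)\le C\delta(w_\phi+L_\phi\sqrt u)$. This proves (7). ∎

## 8. Proof of Proposition 4

**Part 1.** Use the notation from the proof of Theorem 1, now for arbitrary data. If $X$ has rank less than $d_1$, the likelihood is unbounded in $S$.

Otherwise, suppose an MLE exists. By equivariance, we may assume that $H=0$ minimizes $F_P$. The linear map $K\mapsto(I-P)KP$ takes $\mathfrak p$ into a space of dimension
$$d_1(m-d_1)=N-d_1^2<d_2^2/2\le\dim\mathfrak p .$$
So some nonzero $K\in\mathfrak p$ commutes with $P$. Then $F_P(tK)=t\operatorname{tr}(PK)$, and minimality at $0$ forces this to vanish for all $t$. The MLE is therefore not unique.

**Part 2.** Let $\mathcal I$ be $\{a\}$ or $[k]$. Regard $\mathfrak p_{\mathcal I}$ as acting on $\mathbb R^N$, and let $q'\ge2$ be its dimension.

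By (9) and Markov's inequality, the set
$$\{H:\ |H|\le2\sqrt{q'},\ \|H\|\le C\sqrt N\}$$
has Gaussian measure at least $1/2$. By a volume bound, a ball of radius $c_1\sqrt{q'}$ has Gaussian measure at most $(c_1\sqrt e)^{q'}$. For small $c_1$, the set therefore contains at least $e^{2q'}$ points at mutual distance at least $c_1\sqrt{q'}$.

Rescale these points by $c_2/\sqrt N$, with $c_2$ small. The resulting family satisfies
$$\|H\|\le1,\qquad N|H|^2\le q',\qquad |H-H'|\ge c\sqrt{q'/N}\quad(H\ne H').$$
Under the precision factors $e^{H_b}$, with $H_b=0$ for $b\notin\mathcal I$, the law of the data has relative entropy
$$\tfrac12\operatorname{tr}(e^{-H}-I+H)\le \tfrac12N|H|^2\le q'/2$$
with respect to the standard Gaussian. By Fano's inequality, any rule for identifying $H$ errs, for some member of the family, with probability at least $1-(q'/2+\log2)/(2q')\ge1/2$.

For symmetric $A,B$ we have $d_{\rm FR}(e^A,e^B)\ge\|A-B\|_F/\sqrt2$ [B, Theorem 6.1.4]. So for $\mathcal I=\{a\}$, the $a$-th factors are $c\sqrt{d_a^3/N}$-separated in $d_{\rm FR}$. For $\mathcal I=[k]$, the full precision matrices are $c\sqrt{q/n}$-separated. Rounding an estimator to the nearest member of the family gives both Fisher–Rao bounds. The Thompson bound follows from $d_{\rm op}\ge\sqrt{2/d_a}\,d_{\rm FR}$. ∎

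## References

All references other than [FORW] are cited from memory. No proof above relies on [HC].

- [B] R. Bhatia, *Positive Definite Matrices*, Princeton, 2007.
- [DM] H. Derksen, V. Makam, Maximum likelihood estimation for matrix normal models via quiver representations, *SIAM J. Appl. Algebra Geom.*, 2021.
- [DMW] H. Derksen, V. Makam, M. Walter, Maximum likelihood estimation for tensor normal models via castling transforms, *Forum Math. Sigma*, 2022.
- [FORW] C. Franks, R. Oliveira, A. Ramachandran, M. Walter, Near optimal sample complexity for matrix and tensor normal models via geodesic convexity (the source paper).
- [HC] H. He, G. Cheng, Tensor-normal maximum likelihood estimation at the operator-norm sample threshold, preprint, 2026.
- [HMT] N. Halko, P.-G. Martinsson, J. Tropp, Finding structure with randomness, *SIAM Review*, 2011.
- [HT] U. Haagerup, S. Thorbjørnsen, Random matrices and K-theory for exact C\*-algebras, *Doc. Math.*, 1999.
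- [P1] G. Pisier, Probabilistic methods in the geometry of Banach spaces, Lecture Notes in Math. 1206, 1986.
- [P2] G. Pisier, Grothendieck's theorem, past and present, *Bull. Amer. Math. Soc.*, 2012.
- [V] R. Vershynin, *High-Dimensional Probability*, first edition, Cambridge, 2018.
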